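# Wall slip rules out the ultimate regime of two-dimensional Rayleigh–Bénard convection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two-dimensional convection between flat or rough walls with the Navier slip condition. At fixed slip length and fixed finite Prandtl number, the best known bound on heat transport has been $\mathrm{Nu}\lesssim\mathrm{Ra}^{1/2}$. We prove that $\mathrm{Nu}=o(\mathrm{Ra}^{1/2})$ whenever the slip length and the roughness scale are much larger than $\mathrm{Ra}^{-1/2}$. For fixed walls and any fixed positive slip length we prove $\mathrm{Nu}\lesssim\mathrm{Ra}^{2/5}$, uniformly in the Prandtl number. For no-slip walls we show that $\mathrm{Nu}\gtrsim\mathrm{Ra}^{1/2}$ requires a non-vanishing skin-friction coefficient. The main tool is a weighted vorticity estimate adapted from work of Gérard-Varet, Lacave, Nguyen and Rousset on the inviscid limit.

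## 1. Introduction

### 1.1 Setting

Fix $\Gamma>0$ and smooth $\Gamma$-periodic functions $\eta_0,\eta_1$ with $\eta_0<1+\eta_1$. For $1/\varepsilon\in\mathbb N$ let
$$\Omega=\{x_1\in\mathbb R/\Gamma\mathbb Z,\quad \varepsilon\eta_0(x_1/\varepsilon)<x_2<1+\varepsilon\eta_1(x_1/\varepsilon)\},$$
with lower wall $\Sigma_0$ and upper wall $\Sigma_1$. The case $\varepsilon=1$ is an arbitrary channel between two smooth periodic graphs. Small $\varepsilon$ describes fine roughness with slopes of order one.

Let $n$ be the outer unit normal and $\tau=(-n_2,n_1)$. Let $\mathbb Du$ be the symmetric part of $\nabla u$. The Boussinesq equations are
$$\Pr{}^{-1}(\partial_tu+u\cdot\nabla u)+\nabla p=\Delta u+\mathrm{Ra}\,Te_2,\qquad \operatorname{div}u=0,\qquad \partial_tT+u\cdot\nabla T=\Delta T,$$
with $T=1$ on $\Sigma_0$, $T=0$ on $\Sigma_1$, and
$$u\cdot n=0,\qquad 2(\mathbb Du\,n)\cdot\tau+L_s^{-1}u\cdot\tau=0\qquad\text{on }\partial\Omega .$$
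Here $\mathrm{Ra}\ge2$ and $0<\Pr<\infty$. The slip length is $L_s\in[0,\infty]$, where $L_s=\infty$ means stress-free and $L_s=0$ means $u=0$ on $\partial\Omega$.

Throughout, a *solution* is smooth on $\overline\Omega\times[0,\infty)$ and satisfies $0\le T\le1$. The maximum principle propagates the latter condition from $t=0$. We write
$$\langle g\rangle=\limsup_{t\to\infty}\frac1t\int_0^tg,\qquad \mathrm{Nu}=\frac1\Gamma\Big\langle\int_{\Sigma_0}\partial_nT\Big\rangle .$$
Constants $C$ depend only on $\Gamma,\eta_0,\eta_1$. They do not depend on $\mathrm{Ra}$, $\Pr$, $L_s$, $\varepsilon$ or the solution.

### 1.2 Previous results

The *ultimate regime* is the conjectured law $\mathrm{Nu}\sim\mathrm{Ra}^{1/2}$ at fixed $\Pr$, possibly with logarithmic corrections. It would saturate the exponent in the classical bound $\mathrm{Nu}\lesssim\mathrm{Ra}^{1/2}$ [8, 9].

For flat stress-free walls in two dimensions, Whitehead and Doering [15] excluded this regime by proving $\mathrm{Nu}\lesssim\mathrm{Ra}^{5/12}$. Ding, Jin, Li and Wen [7] recently improved the bound to $\mathrm{Ra}^{2/5}$ using the fourth moment of the vorticity. Both proofs rely on the vorticity vanishing at the walls.

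Friction or curvature makes the walls produce vorticity. In that case the following bounds are known.

- For flat walls, Drivas, Nguyen and Nobili [9] proved $\mathrm{Nu}\lesssim\mathrm{Ra}^{5/12}+L_s^{-2}\mathrm{Ra}^{1/2}$ when $L_s\Pr\ge\mathrm{Ra}^{3/4}$.
- For flat walls and $L_s\ge1$, Bleitner and Nobili [3] proved $\mathrm{Nu}\lesssim\mathrm{Ra}^{5/12}+(L_s\Pr)^{-1/6}\mathrm{Ra}^{1/2}$. Their bound for $L_s<1$ contains the term $L_s^{-2/3}\Pr^{-1/6}\mathrm{Ra}^{1/2}$.
- For curved walls, they obtained $\mathrm{Nu}\lesssim\mathrm{Ra}^{3/7}$ when $\Pr\ge\mathrm{Ra}^{5/7}$ and the friction and curvature are small [2]. Bleitner [1] proved $\mathrm{Nu}\lesssim\mathrm{Ra}^{5/12}+\Pr^{-1/6}\mathrm{Ra}^{1/2}$ without these restrictions.
- At $\Pr=\infty$, Seis [13] obtained bounds ranging from $\mathrm{Ra}^{1/3}$ for very small slip lengths to $\mathrm{Ra}^{5/12}$ for larger ones.

At fixed finite $\Pr$ and $L_s$, none of these improves on the exponent $1/2$. It has therefore been open whether the Whitehead–Doering obstruction to the ultimate regime survives any wall friction or curvature. We show that it does.

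### 1.3 New results

Put $\Lambda=\log(2+\min\{\Pr,\mathrm{Ra}\})$.

**Theorem 1.** *Let $L_s>0$ and $\ell=\min\{L_s,\varepsilon\}$. Every solution satisfies*
$$\mathrm{Nu}\le C\Big[\mathrm{Ra}^{2/5}+\Big(\frac{\mathrm{Ra}^3}{\ell\,\Pr}\Big)^{1/7}+\Big(\frac{\Lambda^2\,\mathrm{Ra}}{\ell}\Big)^{1/3}\Big].$$
*In particular, with a constant that also depends on $\Pr$,*
$$\mathrm{Nu}\le C_{\Pr}\,\mathrm{Ra}^{1/2}\,\big(\ell\,\mathrm{Ra}^{1/2}\big)^{-1/7}.\tag{1}$$

Thus $\mathrm{Nu}\gtrsim\mathrm{Ra}^{1/2}$ is possible only if the slip length or the roughness scale is $O(\mathrm{Ra}^{-1/2})$. This is the thickness that the thermal boundary layer would then have. If $\ell\ge\mathrm{Ra}^{-\beta}$ with $\beta<1/2$, the heat-transport exponent is at most $(3+\beta)/7<1/2$.

For fixed walls we reach the best known stress-free exponent, with no condition on $\Pr$ or on the size of the curvature.

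**Theorem 2.** *Let $\varepsilon=1$. There are constants $C$ and $C_*$, depending only on the channel, such that every solution with*
$$C_*\,\mathrm{Ra}^{-1/20}\log\mathrm{Ra}\le L_s\le\infty$$
*satisfies $\mathrm{Nu}\le C\,\mathrm{Ra}^{2/5}$. In particular, $\mathrm{Nu}=O(\mathrm{Ra}^{2/5})$ for every fixed $L_s>0$, uniformly in $\Pr$.*

Theorem 1 follows from an inequality that also holds for no-slip walls.

**Theorem 3.** *Let $L_s\in[0,\infty]$, $\omega=\partial_1u_2-\partial_2u_1$ and $B=\langle\int_{\partial\Omega}\omega^2\rangle^{1/2}$. Every solution satisfies*
$$\mathrm{Nu}\le C\Big[\mathrm{Ra}^{2/5}+\Big(\frac{\mathrm{Ra}}{\varepsilon}\Big)^{1/3}+\Big(\frac{\mathrm{Ra}^2B^2}{\Pr}\Big)^{1/8}+(\Lambda B)^{1/2}\Big].$$

For no-slip walls, $C_f=B/\mathrm{Ra}$ is, up to a geometric factor, the root-mean-square skin-friction coefficient based on the free-fall velocity. At fixed $\Pr$ and $\varepsilon=1$, Theorem 3 and the classical bound give
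$$\mathrm{Nu}\lesssim\mathrm{Ra}^{2/5}+C_f^{1/4}\,\mathrm{Ra}^{1/2}.$$
So $C_f\to0$ implies $\mathrm{Nu}=o(\mathrm{Ra}^{1/2})$. We do not prove that $C_f\to0$, and the no-slip problem remains open. Nor do we claim that $2/5$ is optimal: steady stress-free rolls suggest $1/3$ [14].

### 1.4 Method

The enstrophy balance contains the wall term $\int_{\partial\Omega}\omega\,\partial_n\omega$. In [1, 2, 3, 9] this term is estimated through the pressure, which produces the contributions of order $\mathrm{Ra}^{1/2}$.

Gérard-Varet, Lacave, Nguyen and Rousset [10, §3.2] met the same wall term in the inviscid limit. They multiply the vorticity equation by $\phi\omega$, where $\phi$ vanishes on the wall and is an approximate supersolution for the adjoint advection–diffusion operator. Then $\partial_n\omega$ drops out, and only the wall values of $\omega$ remain. Their weight is explicit, but its construction needs a Lipschitz bound on the velocity. No useful bound of that kind is available in turbulent convection.

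We obtain the weight by solving a backward equation along the actual flow. Its normal derivative is bounded in $L^3$ of the wall by the energy dissipation alone (Lemma 7). We pair it with a convex function of $\omega$ that is quartic at small amplitude, as in [7], and grows like $|\omega|^{4/3}$ at large amplitude. This growth is what Hölder's inequality permits when the wall vorticity is known only in $L^2$.

For Theorem 2 the multiplier again vanishes on the wall. It is a function of $(|\omega|-\lambda)_+$, where the threshold $\lambda$ follows a short-time average of the dissipation.

## 2. Geometry and energy

We write $\|\cdot\|_p$ for the $L^p(\Omega)$ norm and $\|\cdot\|=\|\cdot\|_2$. Integrals without a domain are over $\Omega$. The average $\langle\cdot\rangle$ is subadditive, satisfies Hölder's inequality, and is unchanged by adding the derivative of a bounded function.

Define the curvature by $\partial_\tau n=\kappa\tau$, so that $|\kappa|\le C/\varepsilon$. The slopes of the walls are bounded, and the vertical gap between them is bounded above and below, uniformly in $\varepsilon$. Integrating along vertical segments gives
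$$\int_{\partial\Omega}|g|\le C\int(|g|+|\nabla g|).\tag{2}$$

**Lemma 4.**

*(a) There is a smooth conformal diffeomorphism $(\xi,y):\overline\Omega\to(\mathbb R/\Gamma'\mathbb Z)\times[0,1]$ with $y=0$ on $\Sigma_0$, such that $C^{-1}\le|\nabla y|\le C$ and $C^{-1}\le\Gamma'\le C$.*

*(b) If $u$ is smooth and $u\cdot n=0$ on $\partial\Omega$, then*
$$\|\nabla u\|\le C\|\mathbb Du\|,\qquad \int_{\partial\Omega}\kappa^2|u|^2\le C\varepsilon^{-1}\|\nabla u\|^2 .$$
*If $\varepsilon=1$ and at least one wall is not flat, then also $\|u\|\le C\|\nabla u\|$.*

*Proof.* Let $m=1+\max_i\|\eta_i\|_\infty$. Only finitely many values of $\varepsilon$ exceed $1/(8m)$. It therefore suffices to prove each assertion for fixed $\varepsilon$ and to check uniformity for $\varepsilon\le1/(8m)$.

(a) Let $y$ be harmonic, with $y=0$ on $\Sigma_0$ and $y=1$ on $\Sigma_1$. By Hopf's lemma, $\nabla y$ is a positive multiple of the upward normal on both walls. Hence $\partial_2y>0$ on $\partial\Omega$, and then in $\overline\Omega$ by the maximum principle. The level sets of $y$ are thus periodic graphs. The conjugate function $\xi$, defined by $\nabla\xi=(\partial_2y,-\partial_1y)$, increases strictly along each of them, by $\Gamma'=\int_{\Sigma_0}|\nabla y|$ per period. This gives the diffeomorphism.

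For uniformity, set $\tilde y(z)=y(\varepsilon z)/\varepsilon$. The function $\tilde y-z_2$ is harmonic and equals $-\eta_i(z_1)$ on the rescaled walls, so it is bounded by $m$. The rescaled walls are translates of fixed graphs, so local Schauder estimates give $|\nabla y|\le C$.

Also $\tilde y\ge m$ on $\{z_2=2m\}$. On $\{\eta_0<z_2<2m\}$, the function $\tilde y$ therefore dominates the fixed harmonic function with boundary values $0$ and $m$. Hopf's lemma for that function gives $\partial_2y\ge C^{-1}$ on $\Sigma_0$. The same bound holds on $\Sigma_1$, and hence throughout $\Omega$.

(b) On a bounded connected Lipschitz domain $Q$, Korn's inequality provides a constant skew matrix $W$ with
$$\|\nabla u-W\|_{L^2(Q)}\le C_Q\|\mathbb Du\|_{L^2(Q)}.$$
If $Q$ is one period of a channel, the traces of $u-Wx$ on its two vertical sides differ by $\Gamma We_1$. Hence $|W|\le C_Q\|\mathbb Du\|_{L^2(Q)}$. This proves the first inequality in any fixed periodic channel.

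For uniformity, apply this result to two flat strips of height $1/2$ whose union is $\{m\varepsilon<x_2<1-m\varepsilon\}$. Near $\Sigma_0$, use the cell
$$Q=\{0<z_1<\Gamma,\ \eta_0(z_1)<z_2<2m\}.$$
On it, Korn's inequality gives
$$\|\nabla u\|_{L^2(Q)}\le C\big(\|\mathbb Du\|_{L^2(Q)}+\|\nabla u\|_{L^2(Q\cap\{z_2>m\})}\big).$$
This estimate is scale invariant. Sum its square over the translates of $\varepsilon Q$ along $\Sigma_0$, and treat $\Sigma_1$ in the same way.

The second inequality is the usual rugosity effect (compare [4]). A flat wall contributes nothing. If $\eta_0$ is not constant, the normals along the bottom $\partial_0Q$ span $\mathbb R^2$. The mean $\bar u$ of $u$ over $Q$ then satisfies
$$|\bar u|\le C\|\bar u\cdot n\|_{L^2(\partial_0Q)}=C\|(u-\bar u)\cdot n\|_{L^2(\partial_0Q)}\le C\|\nabla u\|_{L^2(Q)}.$$
So $\|u\|_{L^2(Q)}+\|u\|_{L^2(\partial_0Q)}\le C\|\nabla u\|_{L^2(Q)}$. Rescaling and summing gives $\int_{\Sigma_0}|u|^2\le C\varepsilon\|\nabla u\|^2$, which suffices because $|\kappa|\le C/\varepsilon$. The upper wall is treated in the same way. For fixed $\varepsilon$, use this argument with $Q$ equal to one period of $\Omega$. That also proves the last assertion. ∎

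For $0<h\le1$, let $\Omega_h=\{y<h\}$. By (a),
$$|\Omega_h|\le Ch,\qquad \int_{\Omega_h}g^2\le Ch^2\int|\nabla g|^2\quad\text{if }g=0\text{ on }\Sigma_0.\tag{3}$$

Define the dissipation
$$\mathcal D=2\|\mathbb Du\|^2+L_s^{-1}\int_{\partial\Omega}|u|^2,$$
omitting the last term if $L_s=0$. The energy identity and Lemma 4(b) give
$$\frac1{2\Pr}\frac d{dt}\|u\|^2+\mathcal D=\mathrm{Ra}\int Tu_2,\qquad \|\omega\|^2+\|\nabla u\|^2\le C\mathcal D.\tag{4}$$

Differentiating $u\cdot n=0$ along the wall gives $\partial_\tau u\cdot n=-\kappa\,u\cdot\tau$. Moreover $\omega=2(\mathbb Du\,n)\cdot\tau-2\,\partial_\tau u\cdot n$. For $L_s>0$ it follows that
$$\omega=(2\kappa-L_s^{-1})\,u\cdot\tau\ \text{ on }\partial\Omega,\qquad \int_{\partial\Omega}\omega^2\le C\ell^{-1}\mathcal D.\tag{5}$$

**Lemma 5.** *We have $\langle\mathcal D\rangle<\infty$ and $\langle\mathcal D\rangle\le CE$, where $E:=\mathrm{Ra}\,\mathrm{Nu}$.*

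*Proof.* Since $\int u_2=\int u\cdot\nabla x_2=0$, Poincaré's inequality bounds $\int Tu_2$ by a multiple of $\mathcal D^{1/2}$. Then (4) gives $\langle\mathcal D\rangle<\infty$.

Let $q_0=\int_{\Sigma_0}\partial_nT$ and $q_1=-\int_{\Sigma_1}\partial_nT$, so that $q_0-q_1=\frac d{dt}\int T$. Since $0\le T\le1$, we have $\partial_nT\ge0$ on $\Sigma_0$ and $\partial_nT\le0$ on $\Sigma_1$. Also $0\le x_2+m\le2m$. The temperature equation gives
$$\int Tu_2=\frac d{dt}\int(x_2+m)T-\int_{\partial\Omega}(x_2+m)\partial_nT-\Gamma\le\frac d{dt}\int(x_2+m)T+2mq_1 .$$
Insert this in (4) and average, using $\langle q_1\rangle=\Gamma\,\mathrm{Nu}$. ∎

## 3. Reduction to near-wall vorticity

Set
$$M(h)=\Big\langle\frac1h\int_{\Omega_h}|\omega|\Big\rangle .$$
All sums over $h$ run over the dyadic numbers $1,\frac12,\frac14,\dots$. The next lemma is an $L^1$ version of the localization principle used in [12, 3].

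**Lemma 6.** *There is $C_0\ge1$ such that, for $0<\delta\le1$,*
$$\mathrm{Nu}\le\frac{C_0}\delta+C_0\,\delta\sum_{h\ge\delta}M(h).$$

*Proof.* Test the temperature equation with $\chi=(1-y/\delta)_+$:
$$q_0=\frac d{dt}\int\chi T+\int\nabla\chi\cdot\nabla T-\int Tu\cdot\nabla\chi .$$
By conformal invariance,
$$\int\nabla\chi\cdot\nabla T=\frac1\delta\int_0^{\Gamma'}(1-T(\xi,\delta))\,d\xi\le\frac{\Gamma'}\delta .$$

Write $u=(-\partial_2\Psi,\partial_1\Psi)$. The stream function $\Psi$ is constant on each wall, and is therefore periodic. In conformal coordinates,
$$|u\cdot\nabla y|\,dx=|\partial_\xi\Psi|\,d\xi\,dy,\qquad \omega\,dx=\Delta_{\xi,y}\Psi\,d\xi\,dy .$$
Up to an affine function of $y$, we recover $\Psi$ from its periodically extended Laplacian through the Dirichlet Green function of $\mathbb R\times(0,1)$,
$$G(\xi,y,y')=\frac1{4\pi}\log\frac{\cosh\pi\xi-\cos\pi(y+y')}{\cosh\pi\xi-\cos\pi(y-y')}.$$
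This function is even in $\xi$ and decreases to zero as $|\xi|\to\infty$. Since $\sin\theta/\theta$ decreases on $(0,\pi)$,
$$\int_{\mathbb R}|\partial_\xi G|\,d\xi=2G(0,y,y')=\frac1\pi\log\frac{\sin\frac\pi2(y+y')}{\sin\frac\pi2|y-y'|}\le\frac1\pi\log\frac{y+y'}{|y-y'|}.$$

For $y<\delta$, the last logarithm is at most $4\delta/y'$ if $y'\ge2\delta$, and at most $\log(3\delta/|y-y'|)$ otherwise. Its integral over $0<y<\delta$ is thus at most $C\delta^2/\max\{\delta,y'\}$. Young's convolution inequality in $\xi$ now gives
$$\Big|\int Tu\cdot\nabla\chi\Big|\le C\delta\int\frac{|\omega|}{\max\{\delta,y\}}\le C\delta\sum_{h\ge\delta}\frac1h\int_{\Omega_h}|\omega| .$$
Averaging in time completes the proof. ∎

By Cauchy–Schwarz, $M(h)\le C(\langle\mathcal D\rangle/h)^{1/2}$. Hence $\mathrm{Nu}<\infty$, and
$$M(h)\le C(E/h)^{1/2}.\tag{6}$$

All our theorems are trivial if $\mathrm{Nu}\le2C_0$, so we assume $\mathrm{Nu}>2C_0$ from now on. Taking $\delta=2C_0/\mathrm{Nu}$ gives
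$$\mathrm{Nu}^2\le C\sum_{h\ge1/\mathrm{Nu}}M(h).\tag{7}$$
Together, (6) and (7) recover the classical bounds
$$\mathrm{Nu}^3\le CE,\qquad \mathrm{Nu}\le C\,\mathrm{Ra}^{1/2}.\tag{8}$$

Our task is to improve (6) for small $h$. To sum the improved bounds we will use, for $a,p>0$,
$$\sum_h\min\{ah^p,(E/h)^{1/2}\}\le C_p\,(aE^p)^{1/(2p+1)}.\tag{9}$$
This follows by splitting the sum where the two expressions are equal and summing two geometric series.

From now on we use the viscous time $s=\Pr\,t$ and put $v=u/\Pr$. Long-time averages are unchanged, and the vorticity equation reads
$$\partial_s\omega+v\cdot\nabla\omega-\Delta\omega=\mathrm{Ra}\,\partial_1T.\tag{10}$$

## 4. The adjoint weight: proofs of Theorems 1 and 3

### 4.1 Construction

Fix $0<h\le1$ and $S>0$. Choose a smooth function $\rho:[0,S+1]\to[0,1]$ that equals $1$ on $[0,S]$ and vanishes near $S+1$. Let $\psi$ solve the backward problem
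$$\partial_s\psi+v\cdot\nabla\psi+\Delta\psi=h^{-2}\rho\,\psi,\qquad \psi|_{\partial\Omega}=1,\qquad \psi|_{s=S+1}=1.\tag{11}$$
After time reversal this is a linear parabolic problem with smooth coefficients. Its solution is identically $1$ near $s=S+1$, so all compatibility conditions hold and $\psi$ is smooth. By the maximum principle, $0\le\psi\le1$.

Our weight is $\phi=1-\psi^2$. It takes values in $[0,1]$, vanishes on $\partial\Omega$, and satisfies
$$-(\partial_s+v\cdot\nabla+\Delta)\phi=2|\nabla\psi|^2+2h^{-2}\rho\,\psi^2.\tag{12}$$

**Lemma 7.**
$$\int_0^{S+1}\!\!\int_{\partial\Omega}|\partial_n\psi|^3\,ds\le C\int_0^{S+1}\big(\Pr{}^{-2}\mathcal D+h^{-3}+\varepsilon^{-3}\big)\,ds .$$

*Proof.* We combine the maximum principle with an $H^2$ estimate, as Constantin and Doering [6] did for the temperature. At a fixed time, put
$$X=\|\Delta\psi\|,\qquad Z=\|\nabla^2\psi\|,\qquad N=\|\partial_n\psi\|_{L^3(\partial\Omega)}.$$
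Since $1-\psi$ vanishes on the walls and is bounded by $1$,
$$\|\nabla\psi\|_4^4=\int(1-\psi)\operatorname{div}(|\nabla\psi|^2\nabla\psi)\le C\|\nabla\psi\|_4^2\,Z .$$
So $\|\nabla\psi\|_4^2\le CZ$. Applying (2) to $|\nabla\psi|^3$ gives
$$N^3\le C\big(\|\nabla\psi\|_3^3+\|\nabla\psi\|_4^2Z\big)\le C(1+Z^2).$$

Because $\psi$ is constant on the walls, integration by parts gives $X^2-Z^2=\int_{\partial\Omega}\kappa(\partial_n\psi)^2$. Hence
$$Z^2\le X^2+C\varepsilon^{-1}(1+Z^2)^{2/3}.$$
Young's inequality now yields
$$N^3+\|\nabla\psi\|_4^4\le C(X^2+\varepsilon^{-3}).\tag{13}$$

Multiply (11) by $\Delta\psi$ and integrate. Both $\partial_s\psi$ and $v\cdot\nabla\psi$ vanish on the walls, and $v$ is divergence-free and tangent to them. Therefore
$$\int\partial_s\psi\,\Delta\psi=-\frac12\frac d{ds}\|\nabla\psi\|^2,\qquad \int(v\cdot\nabla\psi)\Delta\psi=-\sum_{i,j}\int\partial_iv_j\,\partial_i\psi\,\partial_j\psi .$$
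Also $\int\psi\Delta\psi=\int_{\partial\Omega}\partial_n\psi-\|\nabla\psi\|^2\le CN$. By Young's inequality and (13),
$$\begin{aligned}-\frac12\frac d{ds}\|\nabla\psi\|^2+X^2&\le\|\nabla v\|\,\|\nabla\psi\|_4^2+Ch^{-2}N\\&\le\tfrac12X^2+C\big(\|\nabla v\|^2+h^{-3}+\varepsilon^{-3}\big).\end{aligned}$$
Integrate over $[0,S+1]$. The derivative term contributes $\frac12\|\nabla\psi(0)\|^2\ge0$, because $\nabla\psi(S+1)=0$. The lemma follows from (13) and (4). ∎

### 4.2 The weighted vorticity estimate

We may assume $B<\infty$. Put $K=(E/\Pr^2)^{1/3}+\varepsilon^{-1}$.

**Proposition 8.** *For $0<h\le1$,*
$$M(h)\le C\Big[(h\,\mathrm{Ra}^2E)^{1/4}+(1+hK)^{3/4}B\Big].$$

*Proof.* **Step 1: the convex function.** For $\mu>0$, define the even function $F$ by
$$F''(w)=w^2(\mu^2+w^2)^{-4/3},\qquad F(0)=F'(0)=0 .$$
With absolute constants,
$$F''\le\mu^{-8/3}w^2,\qquad F\le C|w|^{4/3},\qquad |w|^{4/3}\le\mu^{4/3}+CF,\qquad (F')^2\le CFF''.\tag{14}$$
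Indeed, scaling reduces these inequalities to the case $\mu=1$. In that case $(F,F',F'')$ is asymptotic to $(w^4/12,\,w^3/3,\,w^2)$ as $w\to0^+$, and to $(\frac94w^{4/3},\,3w^{1/3},\,w^{-2/3})$ as $w\to\infty$. All three functions are continuous and positive in between.

The function $f=\sqrt F$ is $C^1$ and satisfies $(f')^2\le CF''$. Below, $F$, $f$ and their derivatives are evaluated at $\omega$.

**Step 2: the weighted identity.** By (10),
$$(\partial_s+v\cdot\nabla-\Delta)F=-F''|\nabla\omega|^2+\mathrm{Ra}\,F'\partial_1T .$$
Multiply by $\phi$, integrate by parts, and use (12). On the walls $\phi=0$ and $\partial_n\phi=-2\partial_n\psi$. We obtain
$$\begin{aligned}\frac d{ds}\int\phi F&+\int\phi F''|\nabla\omega|^2+2\int F\big(|\nabla\psi|^2+h^{-2}\rho\psi^2\big)\\&=2\int_{\partial\Omega}F\,\partial_n\psi-\mathrm{Ra}\int T\big(\phi F''\partial_1\omega-2\psi F'\partial_1\psi\big).\end{aligned}$$
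No normal derivative of $\omega$ appears.

Since $T,\phi,\psi$ take values in $[0,1]$, the last inequality in (14) gives
$$\mathrm{Ra}\,|T\phi F''\partial_1\omega|\le\tfrac12\phi F''|\nabla\omega|^2+\tfrac12\mathrm{Ra}^2F'',$$
$$2\,\mathrm{Ra}\,|T\psi F'\partial_1\psi|\le F|\nabla\psi|^2+C\,\mathrm{Ra}^2F''.$$
Set
$$I=\int\Big(\tfrac12\phi F''|\nabla\omega|^2+F|\nabla\psi|^2+2h^{-2}\rho\psi^2F\Big)\ge0 .$$
Using (14) again,
$$\frac d{ds}\int\phi F+I\le C\int_{\partial\Omega}|\partial_n\psi|\,|\omega|^{4/3}+C\,\mathrm{Ra}^2\mu^{-8/3}\mathcal D.\tag{15}$$

**Step 3: removing the weight.** We have $f=\phi f+\psi^2f$. The function $\phi f$ vanishes on $\Sigma_0$, and
$$|\nabla(\phi f)|^2\le C\big(\phi F''|\nabla\omega|^2+F|\nabla\psi|^2\big).$$
For $s\le S$ we have $\rho=1$, so (3) gives
$$\int_{\Omega_h}F\le2\int_{\Omega_h}(\phi f)^2+2\int\psi^2F\le Ch^2I.\tag{16}$$

**Step 4: averaging.** Integrate (15) over $[0,S+1]$. By (16) and Hölder's inequality,
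$$\begin{aligned}h^{-2}\int_0^S\!\!\int_{\Omega_h}F\le{}&C\int F(\omega(0))+C\,\mathrm{Ra}^2\mu^{-8/3}\int_0^{S+1}\mathcal D\\&+C\Big(\int_0^{S+1}\!\!\int_{\partial\Omega}|\partial_n\psi|^3\Big)^{1/3}\Big(\int_0^{S+1}\!\!\int_{\partial\Omega}\omega^2\Big)^{2/3}.\end{aligned}$$
Lemma 7 eliminates $\psi$ from this inequality. Divide by $S$ and let $S\to\infty$:
$$\Big\langle\frac1h\int_{\Omega_h}F\Big\rangle\le Ch\,\mathrm{Ra}^2E\,\mu^{-8/3}+C(1+hK)B^{4/3}.$$
By Hölder's inequality and (14),
$$M(h)^{4/3}\le C\Big[\mu^{4/3}+h\,\mathrm{Ra}^2E\,\mu^{-8/3}+(1+hK)B^{4/3}\Big].$$
Choose $\mu=(h\,\mathrm{Ra}^2E)^{1/4}$. ∎

### 4.3 Conclusion

*Proof of Theorem 3.* In (7), bound $M(h)$ by the smaller of the bounds in (6) and Proposition 8.

If $hK\ge1$, then $(1+hK)^{3/4}\le C(hK)^{3/4}$. The number of dyadic $h$ with $1/\mathrm{Nu}\le h<1/K$ is at most $C\log(2+\mathrm{Nu}/K)$. This is at most $C\Lambda$, because (8) gives
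$$\mathrm{Nu}/K\le C\min\{\Pr{}^{2/3},\mathrm{Ra}^{1/2}\}.$$
Applying (9) with $p=1/4$ and with $p=3/4$, we find
$$\mathrm{Nu}^2\le C\Big[(\mathrm{Ra}\,E)^{1/3}+(KE)^{3/10}B^{2/5}+\Lambda B\Big].$$

Insert the definition of $K$, and use $(E/\varepsilon)^{3/10}B^{2/5}\le(E/\varepsilon)^{1/2}+B$. This gives
$$\mathrm{Nu}^2\le C\Big[(\mathrm{Ra}\,E)^{1/3}+\Big(\frac E\varepsilon\Big)^{1/2}+\Big(\frac{E^2B^2}{\Pr}\Big)^{1/5}+\Lambda B\Big].$$
Thus $\mathrm{Nu}^2$ is at most a constant times one of these four terms. Substituting $E=\mathrm{Ra}\,\mathrm{Nu}$ and solving in each case gives the four terms of the theorem. ∎

*Proof of Theorem 1.* By (5) and Lemma 5, $B^2\le C\,\mathrm{Ra}\,\mathrm{Nu}/\ell$. If the third term in Theorem 3 is the largest, then $\mathrm{Nu}^7\le C\,\mathrm{Ra}^3/(\ell\Pr)$. If the fourth is the largest, then $\mathrm{Nu}^3\le C\Lambda^2\mathrm{Ra}/\ell$. The second is at most $(\mathrm{Ra}/\ell)^{1/3}$. This proves the first assertion.

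If $\ell\,\mathrm{Ra}^{1/2}\ge1$, both $\mathrm{Ra}^{2/5}$ and $(\mathrm{Ra}/\ell)^{1/3}$ are at most $(\mathrm{Ra}^3/\ell)^{1/7}$, which gives (1). If $\ell\,\mathrm{Ra}^{1/2}<1$, then (1) follows from (8). ∎

## 5. A moving threshold: proof of Theorem 2

Bounding the vorticity by its wall values and closing the estimate by interpolation is a classical technique for Navier conditions [5, 11], also used in [9, 10]. With a constant threshold, [9] obtains vorticity bounds of order $\mathrm{Ra}$, which are too large for (7). We use a threshold that rises during bursts of dissipation and relaxes quickly afterwards.

Let $\varepsilon=1$ and $A=\max\{1,L_s^{-1}\}$. Put $\sigma=\min\{1,L_s^{-1}\}$ if both walls are flat, and $\sigma=1$ otherwise. Then
$$\sigma^2\|u\|^2\le C\mathcal D,\qquad |\omega|\le CA\sigma|u|\ \text{ on }\partial\Omega.\tag{17}$$
For flat walls, the first inequality follows from $\|u\|^2\le C(\|\nabla u\|^2+\int_{\partial\Omega}|u|^2)$. Otherwise it follows from Lemma 4(b). The second inequality follows from (5).

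The constant $C_*$ will be fixed in Lemma 9. By (8) we may assume that $\mathrm{Ra}$ exceeds any prescribed constant. The hypothesis on $L_s$ then gives
$$A\le\frac{\mathrm{Ra}^{1/20}}{C_*\log\mathrm{Ra}}.\tag{18}$$
We may also assume $\mathrm{Nu}\ge\mathrm{Ra}^{2/5}$, so that $E\ge\mathrm{Ra}^{7/5}$. Set
$$\gamma=\mathrm{Ra}^{2/5},\qquad R=\frac{\mathrm{Ra}^{1/10}}{\log\mathrm{Ra}}.$$
For large $\mathrm{Ra}$ we have $1\le R\le\gamma^{1/2}$.

Define $U(s)>0$ and the threshold $\lambda(s)$ by
$$(U^2)'=\gamma\big(\mathcal D+\mathrm{Ra}^{7/5}-U^2\big),\qquad \lambda=RU,\tag{19}$$
with $U(0)=\mathrm{Ra}^{7/10}+\|u(0)\|+\|\omega(0)\|_\infty$. Directly from (19) and Lemma 5,
$$U\ge\mathrm{Ra}^{7/10},\qquad \lambda'\ge-\tfrac12\gamma\lambda,\qquad \langle U^2\rangle\le\langle\mathcal D\rangle+\mathrm{Ra}^{7/5}\le CE.\tag{20}$$

**Lemma 9.** *If $C_*$ is large enough, then $|\omega|\le\lambda(s)$ on $\partial\Omega$ for all $s\ge0$.*

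*Proof.* The inequality is strict at $s=0$. Suppose that it holds on $[0,s_*]$. We show that then $|\omega|\le\lambda/2$ on $\partial\Omega\times[0,s_*]$. The lemma follows by continuity.

**Step 1: kinetic energy.** Let $k=\sigma^2\|u\|^2$. By (4),
$$k'\le C\,\mathrm{Ra}\sqrt k\le\gamma k+C\,\mathrm{Ra}^2/\gamma .$$
Since $\mathrm{Ra}^2/\gamma\le\gamma\,\mathrm{Ra}^{7/5}$, (17) gives
$$k'+\gamma k\le C_1\gamma(\mathcal D+\mathrm{Ra}^{7/5})$$
for some $C_1\ge1$. Comparison with (19) yields $k\le C_1U^2$, that is,
$$\sigma\|u\|\le CU.\tag{21}$$

**Step 2: vorticity above the threshold.** Put
$$\zeta=(|\omega|-\lambda)_+,\qquad g=\zeta^{3/2},\qquad Y=\int\zeta^3 .$$
On $[0,s_*]$, the function $\zeta$ vanishes on the walls. Testing (10) with $3\zeta^2\operatorname{sgn}\omega$ gives
$$Y'+6\int\zeta|\nabla\omega|^2=-3\lambda'\int\zeta^2-6\,\mathrm{Ra}\int T\zeta\,\partial_1\omega .$$
The last term is at most $3\int\zeta|\nabla\omega|^2+3\,\mathrm{Ra}^2\int\zeta$. We also have $|\nabla g|^2=\frac94\zeta|\nabla\omega|^2$, $\zeta^2\le\omega^2$ and $\zeta\le\omega^2/\lambda$. Hence
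$$Y'+\|\nabla g\|^2\le C\big(\gamma\lambda+\mathrm{Ra}^2/\lambda\big)\mathcal D\le C\gamma^{3/2}U\mathcal D.\tag{22}$$
The last step uses $1\le R\le\gamma^{1/2}$ and $\mathrm{Ra}^2\le\gamma^{3/2}U^2$.

The Gagliardo–Nirenberg inequality on $H^1_0(\Omega)$ states that $\|g\|\le C\|g\|_{4/3}^{2/3}\|\nabla g\|^{1/3}$. Since $\|g\|_{4/3}^{4/3}=\|\zeta\|^2\le C\mathcal D$, it gives $Y\le C\mathcal D\|\nabla g\|^{2/3}$. By Young's inequality, for every $b>0$,
$$(bY)^{3/4}\le\|\nabla g\|^2+Cb\mathcal D .$$
Take $b=16a\gamma^{3/2}U$, where $a\ge1$ is a constant. Combining with (22),
$$Y'+(bY)^{3/4}\le C_2\,a\,\gamma^{3/2}U\mathcal D,$$
where $C_2$ does not depend on $a$.

Now set $\bar Y=a^3\gamma^{1/2}U^3$. Then $(b\bar Y)^{3/4}=8a^3\gamma^{3/2}U^3$, so (19) gives
$$\bar Y'+(b\bar Y)^{3/4}>\tfrac32a^3\gamma^{3/2}U\mathcal D .$$
Choose $a^2=\max\{1,C_2\}$. We have $Y(0)=0<\bar Y(0)$, and the two differential inequalities exclude a first time at which $Y=\bar Y$. Therefore
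$$\|\zeta\|_3\le C\gamma^{1/6}U\qquad\text{on }[0,s_*].\tag{23}$$

**Step 3: pointwise velocity.** For $0<r\le\frac14\min\{1,\Gamma'\}$, we claim that
$$\|u\|_\infty\le C\big(r^{-1}\|u\|+r\lambda+r^{1/3}\|\zeta\|_3\big).\tag{24}$$
Work in the coordinates $(\xi,y)$. There $|\nabla\Psi|$ is comparable to $|u|$, and $|\Delta\Psi|\le C(\lambda+\zeta)$. Given a point $P$, subtract from $\Psi$ its value on the nearest wall and extend it oddly across that wall. The extension is $C^{1,1}$ on the disc $D_r(P)$. Apply the Cauchy–Pompeiu formula to $\partial_\xi\Psi-i\partial_y\Psi$ on concentric discs and average over their radii:
$$|\nabla\Psi(P)|\le\frac C{r^2}\int_{D_r(P)}|\nabla\Psi|+C\int_{D_r(P)}\frac{|\Delta\Psi(P')|}{|P'-P|}\,dP'.$$
On $D_r(P)$, the kernel $|P'-P|^{-1}$ has $L^1$ norm $Cr$ and $L^{3/2}$ norm $Cr^{1/3}$. Hölder's inequality gives (24).

**Step 4: closing the estimate.** Take $r=\mathrm{Ra}^{-1/20}$. Each of $r^{-1}$, $rR$ and $r^{1/3}\gamma^{1/6}$ is at most $\mathrm{Ra}^{1/20}$. By (17), (21), (23), (24) and then (18),
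$$|\omega|\le C_3A\,\mathrm{Ra}^{1/20}U\le\frac{C_3}{C_*}\lambda\qquad\text{on }\partial\Omega\times[0,s_*].$$
The constant $C_3$ does not depend on $C_*$ or $s_*$. Choose $C_*=2C_3$. ∎

*Proof of Theorem 2.* For $\mu>0$, let $\zeta_\mu=(|\omega|-\lambda-\mu)_+$. By Lemma 9 it vanishes on the walls at all times. Testing (10) with $2\zeta_\mu\operatorname{sgn}\omega$ and using (20), we obtain
$$\frac d{ds}\|\zeta_\mu\|^2+2\|\nabla\zeta_\mu\|^2\le\gamma\lambda\int\zeta_\mu+2\,\mathrm{Ra}\int|\nabla\zeta_\mu| .$$
We have $\lambda\zeta_\mu\le\omega^2$. Moreover, $\nabla\zeta_\mu$ vanishes almost everywhere outside $\{|\omega|>\mu\}$, a set of measure at most $\|\omega\|^2/\mu^2$. So the last term is at most $\|\nabla\zeta_\mu\|^2+\mathrm{Ra}^2\mu^{-2}\|\omega\|^2$. Averaging gives
$$\big\langle\|\nabla\zeta_\mu\|^2\big\rangle\le C\big(\gamma+\mathrm{Ra}^2\mu^{-2}\big)E .$$

Now $|\omega|\le\lambda+\mu+\zeta_\mu$. By (20), $\langle\lambda\rangle\le CRE^{1/2}$. By (3), $h^{-1}\int_{\Omega_h}\zeta_\mu\le Ch^{1/2}\|\nabla\zeta_\mu\|$. Choosing $\mu=(h\,\mathrm{Ra}^2E)^{1/4}$, we find
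$$M(h)\le C\Big[RE^{1/2}+(h\gamma E)^{1/2}+(h\,\mathrm{Ra}^2E)^{1/4}\Big].$$

By (8), the sum in (7) has at most $C\log\mathrm{Ra}$ terms. Combine the last bound with (6), and apply (9) with $p=1/2$ and with $p=1/4$:
$$\mathrm{Nu}^2\le C\Big[\big(R\log\mathrm{Ra}+\gamma^{1/4}\big)E^{1/2}+(\mathrm{Ra}\,E)^{1/3}\Big].$$
Since $R\log\mathrm{Ra}=\gamma^{1/4}=\mathrm{Ra}^{1/10}$ and $E=\mathrm{Ra}\,\mathrm{Nu}$, this reads
$$\mathrm{Nu}^2\le C\big(\mathrm{Ra}^{3/5}\mathrm{Nu}^{1/2}+\mathrm{Ra}^{2/3}\mathrm{Nu}^{1/3}\big).$$
Whichever term is larger, it follows that $\mathrm{Nu}\le C\,\mathrm{Ra}^{2/5}$. ∎
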